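\documentclass[10pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\begin{document}

\title{{\bf Algebraic relations between two conjugate algebraic numbers}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The irreducible polynomials $F(x,y)$ over a number field $K$ for which $F(\alpha,\alpha')=0$ has infinitely many solutions in $K$-conjugate algebraic numbers are characterized. The number of solutions is finite exactly when every branch of the algebraic function defined by $F$ induces an automorphism of infinite order on some curve. This extends the Dubickas--Smyth form of Hilbert's Theorem 90 to equations of arbitrary degree. It is also shown that an algebraic power series which has finite order under composition modulo infinitely many primes is algebraically conjugate to a M\"obius transformation. Both results are deduced from a Bertini--Noether theorem which applies to all the iterates of a correspondence at once.
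\end{abstract}

\section{Introduction.}

Let $K$ be a number field. Dubickas and Smyth \cite{ds} extended Hilbert's Theorem 90 by deciding which algebraic numbers are quotients or differences of two conjugates over $K$. \bigskip

\noindent {\bf The Dubickas--Smyth Criterion.} {\it Let $\beta \neq 0$ be algebraic. There are nonzero $K$-conjugates with $\alpha'=\beta\alpha$ if and only if, for some $\tau \in \mathrm{Gal}(\Qb/K)$, the product of the distinct numbers $\tau^i\beta$ is a root of unity. There are $K$-conjugates with $\alpha'=\alpha+\beta$ if and only if, for some $\tau$, the sum of these numbers is $0$.} \bigskip

The same question can be asked of any relation between two conjugates. Let $F \in K[x,y]$ be irreducible and of positive degree in each variable. By a {\it solution} of
\begin{equation}
F(\alpha,\alpha')=0
\end{equation}
we will always mean a pair of algebraic numbers which are conjugate over $K$. When does (1) have infinitely many solutions? \medskip

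Most earlier work on relations between conjugates concerns linear or monomial equations. Smyth \cite{sm} conjectured a local criterion for homogeneous linear relations over $\mathbb{Q}$. Ellenberg and Hardt \cite{eh} proved it in a probabilistic form, and they leave equations of higher degree as an open question in that setting. For nonlinear $F$, solutions of (1) are known to arise when the algebraic function defined by $F$ lifts the Frobenius map at some prime, because a Frobenius automorphism then acts on its periodic points as the function does. See Medvedev and Scanlon \cite{ms} for polynomials, and Morton \cite{mo} for a function coming from complex multiplication. A general $F$ has no such prime. Every solution gives a periodic orbit $\alpha,\tau\alpha,\tau^2\alpha,\dots$, but the analytic theory of these orbits (see \cite{dkw}) does not say whether the Galois group rotates any of them. \medskip

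In this paper I answer the question for every $F$ and every $K$. Let $\Omega$ be an algebraic closure of $\Qb(t)$. A {\it branch} of $F$ is an automorphism $\sigma$ of $\Omega/K$ for which $F(t,\sigma t)=0$. The branch is {\it of translation type} if it restricts to an automorphism of infinite order of some subfield of $\Omega$ which is finitely generated over $K$. \bigskip

\noindent {\bf Theorem 1.} {\it Equation (1) has only finitely many solutions if and only if every branch of $F$ is of translation type.} \bigskip

The subfield in the definition is the function field of a curve of genus $0$ or $1$. Over $\Qb$, a power of $\sigma$ acts on this curve as $u \mapsto \mu u$, as $u \mapsto u+1$, or as a translation of an elliptic curve. Thus the only obstruction to solving (1) is the one found by Dubickas and Smyth, or its elliptic analogue, applied to an algebraic function $u$ of $\alpha$. Their criterion is the case in which $\sigma t=\beta t$ or $\sigma t=t+\beta$, up to conjugation of $\beta$. \bigskip

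\noindent {\bf Corollary.} {\it Equation (1) has infinitely many solutions if}
\begin{enumerate}[(a)]
\item {\it $\deg_x F \neq \deg_y F$; or if}
\item {\it the curve $F=0$ has a point $(x_0,x_0)$ at which exactly one of $F_x$, $F_y$ vanishes.}
\end{enumerate}

By (a), every rational function of degree at least $2$ over $K$ maps infinitely many algebraic numbers to conjugates of themselves. By (b), the equation $y^2+y=x^2$ has infinitely many solutions in conjugates, although $y^2+1=x^2$ has none. The function $u$ need not be rational. For example, let
$$F=(xy+4y-x-1)^2-4x(2y-1)^2, \qquad u=\sqrt{t}, \qquad g(u)=\frac{u+1}{u+2}.$$
Every branch sends $u$ to one of $\pm g(\pm u)$. These four maps have infinite order, so there are only finitely many solutions. Theorem 1 also gives an algorithm which decides whether (1) has a solution with $\alpha \neq \alpha'$ (Corollary 12). \medskip

The proof of Theorem 1 requires us to know that an algebraic function cannot become periodic modulo infinitely many primes, except in the obvious cases. For power series this takes the following form. Recall that, by Eisenstein's theorem, an algebraic power series can be reduced modulo almost all primes. \bigskip

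\noindent {\bf Theorem 2.} {\it Let $h=\lambda z+\cdots \in K[[z]]$, with $\lambda \neq 0$, be algebraic over $K(z)$. The following are equivalent.}
\begin{enumerate}[(a)]
\item {\it $h$ has finite order under composition modulo infinitely many primes.}
\item {\it $h$ has finite order under composition modulo almost all primes.}
\item {\it There is a nonconstant algebraic series $u \in \Qb((z^{1/e}))$, for some $e \ge 1$ and some choice of $h^{1/e}$, such that $u \circ h=\mu u$ with $\mu \in \Qb^\times$, or $u \circ h=u+1$.}
\end{enumerate}

This is an analogue, for iteration, of Grothendieck's conjecture on $p$-curvatures. The analogue for linear $q$-difference equations is a theorem of Di Vizio \cite{dv}, and a version for nonlinear differential equations is conjectured by Lam and Litt \cite{ll}. In the spirit of the latter, Corollary 13 shows that a linearizing series of $h$ which is integral at infinitely many primes must be algebraic. \medskip

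Both theorems rest on a result about correspondences. A {\it correspondence} on a smooth projective connected curve $X$ is another such curve $C$ with two nonconstant maps $s,r:C \rightarrow X$. A {\it path} of length $n$ is a point of the fibre product
$$C^{(n)}=\{(c_0,\dots,c_{n-1}) \in C^n : r(c_i)=s(c_{i+1}), \ 0 \le i \le n-2\}.$$
Its {\it vertices} are $s(c_0),\dots,s(c_{n-1}),r(c_{n-1})$. Borrowing a term of Willis \cite{wi}, we call the correspondence {\it tidy of degree $d$} if $\deg s=\deg r=d$ and, for every $n \ge 1$, the curve $C^{(n)}$ is irreducible and the map $C^{(n)} \rightarrow X \times X$ given by the first and last vertex is generically injective. \bigskip

\noindent {\bf Theorem 3.} {\it For every tidy correspondence over $\Qb$ there is a number $p_0$ such that, at every place of $\Qb$ above a prime $p>p_0$, the reductions of all the curves $C^{(n)}$, $n \ge 1$, are irreducible.} \bigskip

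The Bertini--Noether theorem gives this for each single $n$. The point is that $p_0$ does not depend on $n$. The injectivity hypothesis cannot be dropped: for the conic $y^2=x^2+1$ every $C^{(n)}$ is irreducible over $\Qb$, but $C^{(p)}$ is reducible modulo every odd prime $p$. \medskip

Section 2 contains the easy half of Theorem 1. Theorem 3 is proved in Sections 3 and 4. In Section 5 a theorem of Chatzidakis and Hrushovski \cite{ch} is used to pass from a branch to a correspondence, and Theorem 1 is completed by lifting cycles from characteristic $p$. These cycles come from points at which the correspondence agrees with a Frobenius map. Such points were used to produce periodic orbits by Fakhruddin \cite{fa}, following Hrushovski \cite{hr}, and by Borisov and Sapir \cite{bs}. Here we must also show that the cycles are isolated, and that the Galois action survives lifting even when Hensel's Lemma does not apply. Theorem 2 is proved in Section 6.

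\section{Branches which act on a curve.}

\noindent {\bf Proposition 4.} {\it If every branch of $F$ is of translation type, then (1) has only finitely many solutions.} \medskip

\noindent {\it Proof.} For a finite Galois extension $M$ of $K(t)$ in $\Omega$, let $\mathcal{B}_M$ be the finite set of $K$-embeddings $\varphi:M \rightarrow \Omega$ with $F(t,\varphi t)=0$. Every $K$-embedding of $\Omega$ into itself is onto, so the inverse limit of the sets $\mathcal{B}_M$ is the set of branches. An inverse limit of nonempty finite sets is nonempty. Hence there is an $M$ for which every $\varphi \in \mathcal{B}_M$ restricts to an automorphism of infinite order of some field $L_\varphi$, with $K \subset L_\varphi \subseteq M$. \medskip

Let $(\alpha,\tau\alpha)$ be a solution, and let $w:\Omega \rightarrow \Qb \cup \{\infty\}$ be a place over $\Qb$ with $w(t)=\alpha$. Since $F(\alpha,y)$ is not identically zero, $\tau\alpha$ is the value of $w$ at a root of $F(t,y)$. This root is transcendental over $K$, so it equals $\varphi_0t$ for some $\varphi_0 \in \mathcal{B}_M$. The places $w\varphi_0$ and $\tau w$ of $M$ agree on $K(t)$, and so they differ by an element of $\mathrm{Gal}(M/K(t))$. Thus $w\varphi=\tau w$ on $M$, for some $\varphi \in \mathcal{B}_M$. \medskip

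It follows that $w\varphi^n=\tau^nw$ on $L_\varphi$ for all $n$. The residue field of $L_\varphi$ at $w$ is a number field, so $w$ defines a periodic point of $\varphi$ on the curve of $L_\varphi$. A power of $\varphi$ is a M\"obius transformation of infinite order or a translation of infinite order on a curve of genus $1$, so there are only finitely many such points. As $t$ is algebraic over $L_\varphi$, there are only finitely many possibilities for $\alpha$. $\square$ \bigskip

\noindent {\bf Lemma 5.} {\it Suppose that a branch $\sigma$ restricts to an automorphism of finite order of a field $L_0$ of transcendence degree $1$ over $K$. Then (1) has infinitely many solutions.} \medskip

\noindent {\it Proof.} A power of $\sigma$ fixes $L_0$, over which $t$ is algebraic. Hence the orbit of $t$ is finite, and $\sigma$ has finite order on the finitely generated field $M=K(\sigma^it:i \in \mathbb{Z})$. Choose a transcendental $u \in M$ fixed by $\sigma$. By Hilbert's irreducibility theorem, there are infinitely many $u_0 \in K$ for which just one prime of $M$ lies above $u=u_0$. Then $\sigma$ fixes this prime and induces a $K$-automorphism $\tau$ of its residue field. Apart from the poles of $t$, the residue $\alpha$ of $t$ satisfies $F(\alpha,\tau\alpha)=0$. Each $\alpha$ arises from finitely many primes. $\square$

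\section{The graph of a tidy correspondence.}

Theorem 3 is trivial for $d=1$. In this section and the next, $(C,s,r)$ is tidy of degree $d \ge 2$ over $\Qb$. As in \cite{hp} and \cite{be}, we regard it as a directed graph with vertex set $X(\Qb)$, in which $c \in C(\Qb)$ is an edge from $s(c)$ to $r(c)$. \medskip

Let $B$ be the finite set of endpoints of the edges at which $s$ or $r$ is ramified. Every vertex has at most $d$ incoming and at most $d$ outgoing edges, with equality outside $B$. By the Riemann--Hurwitz formula, the ramification divisors of $s$ and $r$ have the same degree. Hence $|s^{-1}A|=|r^{-1}A|$ for every finite set $A \supseteq B$. The number of edges entering $A$ is therefore equal to the number leaving $A$. We denote this number by $\partial A$. \bigskip

\noindent {\bf Lemma 6.} {\it Let $A_0 \supseteq B$ be finite, let $v_1,v_2,\dots$ be an infinite sequence of distinct vertices outside $A_0$, and put $A_i=A_0 \cup \{v_1,\dots,v_i\}$. Then $\partial A_i$ is unbounded.} \medskip

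\noindent {\it Proof.} Suppose that $\partial A_i \le H$ for all $i \ge 0$, and let $V=\{v_1,\dots,v_n\}$. At most $4H$ edges have exactly one endpoint in $V$. Give an edge between $v_i$ and $v_j$ the weight $|i-j|$. This is the number of sets $A_l$ which the edge enters or leaves, so the edges inside $V$ have total weight at most $2Hn$. \medskip

Fix $k \ge 2$. A given edge occurs at most $kd^{k-1}$ times in paths of length $k$. Hence at most $4Hkd^{k-1}$ such paths end in $V$ without lying in $V$, and those lying in $V$ have total weight at most $2Hnkd^{k-1}$. \medskip

By tidiness, all but finitely many vertices are the ends of $d^k$ paths of length $k$ with distinct initial vertices. If $v_i$ is such a vertex, at most $d^k/2+1$ of these paths lie in $V$ and have weight at most $d^k/4$. Comparing the two counts and letting $n \rightarrow \infty$ gives
$$\left(\frac{d^k}{2}-1\right)\frac{d^k}{4} \le 2Hkd^{k-1}.$$
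This is false for large $k$. $\square$ \bigskip

\noindent {\bf Lemma 7.} {\it There are finite sets $B \subseteq S \subseteq S^+$ and an integer $\ell \ge 1$ such that:}
\begin{enumerate}[(a)]
\item {\it every vertex outside $S^+$ has all its predecessors outside $S$, and at least one outside $S^+$;}
\item {\it every vertex outside $S$ is the end of a path of length $\ell$ which avoids $S$ and starts outside $S^+$.}
\end{enumerate}
{\it Moreover, $S$ can be chosen so that the same statements hold with all arrows reversed, for a suitable set in place of $S^+$.} \medskip

\noindent {\it Proof.} Adjoining one vertex to a finite set $A \supseteq B$ increases $\partial A$ by at most $d$. If all the predecessors of the new vertex lie in $A$, then $\partial A$ does not increase. Form $A^+$ by first adjoining all successors of vertices of $A$, and then repeatedly adjoining a vertex all of whose predecessors are present. By Lemma 6 this stops. So $A^+$ is finite, and the pair $A \subseteq A^+$ satisfies (a). \medskip

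Suppose that some $x \notin A$ cannot be reached from outside $A^+$ by a path avoiding $A$. Let $R$ be the set of initial vertices of the paths which avoid $A$ and end at $x$. Then $x \in R \subseteq A^+ \setminus A$. All predecessors of vertices of $R$ lie in $A \cup R$, so $\partial(A \cup R) \le \partial A$. \medskip

We can pass from $A$ to $A \cup R$ one vertex at a time, keeping $\partial \le (d+1)\partial A$. First adjoin the vertices of $R$ which are successors of vertices of $A$. There are at most $\partial A$ of these. Then adjoin the rest of $R$ in the order in which it entered $A^+$. At each of these later steps the predecessors of the new vertex are already present. \medskip

Start from $A=B$ and enlarge $A$ in this way, for either orientation of the arrows, as long as possible. All the intermediate sets have $\partial \le (d+1)\partial B$. By Lemma 6 the process ends with a finite set $S$. Every vertex outside $S$ can now be reached from outside $S^+$ while avoiding $S$. Since $S^+$ is finite and paths can be prolonged backwards by (a), one length $\ell$ serves for all vertices. $\square$ \bigskip

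In particular, every vertex outside $S$ has a predecessor and a successor outside $S$.

\section{Inertia groups and reduction modulo $p$.}

A {\it generic path} is a path with coordinates in $\Omega$ whose vertices are not constant. Its {\it Galois group} consists of the automorphisms of $\Omega$ which fix the constants and the path. Since $C^{(n)}$ is irreducible, any two generic paths of length $n$ are conjugate. Places of $\Omega$ will be trivial on the constants, so the inertia group of a place is simply its stabilizer. The next lemma will also be used in characteristic $p$, and with the arrows reversed. \bigskip

\noindent {\bf Lemma 8.} {\it Let $\eta$ be a generic path of length $n$, with initial vertex $\xi$ and Galois group $\Gamma$. Let $I \subseteq \Gamma$ be the inertia group of a place $w$ with $w(\xi) \notin S$.}
\begin{enumerate}[(a)]
\item {\it $I$ fixes each of the $d$ edges ending at $\xi$.}
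\item {\it Let $\gamma$ be a path of length $i$ which avoids $S$ and ends at $w(\xi)$, and let $\eta^*$ be a generic path of length $i$ ending at $\xi$. If $C^{(n+i)}$ is irreducible, some $\Gamma$-conjugate of $w$ specializes $\eta^*$ to $\gamma$, and the corresponding conjugate of $I$ fixes $\eta^*$.}
\end{enumerate}

\noindent {\it Proof.} As $r$ is \'etale over $w(\xi)$, the place $w$ maps the edges ending at $\xi$ bijectively to the edges ending at $w(\xi)$. This gives (a). Repeating the argument, exactly one path ending at $\xi$ specializes to $\gamma$, and $I$ fixes this path. By irreducibility, an element of $\Gamma$ carries it to $\eta^*$. $\square$ \bigskip

Fix a generic path which is infinite in both directions, with vertices $\xi_i$, $i \in \mathbb{Z}$. Let $\Gamma[i,i']$ be the Galois group of the segment from $\xi_i$ to $\xi_{i'}$. The group $\Gamma_m=\Gamma[-m,0]$ acts transitively on the set $T_k$ of the $d^k$ paths of length $k$ starting at $\xi_0$. \medskip

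Let $N_m$ be the closed subgroup of $\Gamma_m$ generated by the inertia groups of the places with $w(\xi_{-m}) \notin S$. Define $N_m^+$ in the same way, using $S^+$. Both are normal in $\Gamma_m$. Lemmas 7 and 8 give
\begin{equation}
N_m^+ \subseteq N_m \cap N_{m+1}.
\end{equation}
They also show that
\begin{equation}
\begin{array}{l}
\textrm{each inertia group generating $N_m$ has a $\Gamma_m$-conjugate in $N_{m+1}$,}\\
\textrm{and a $\Gamma_m$-conjugate in $N_n^+$ for each $n \ge m+\ell$.}
\end{array}
\end{equation}

Fix $k$. The images of the groups $\Gamma_m$ in $\mathrm{Sym}(T_k)$ decrease, so for large $m$ they equal a fixed group $G(k)$. From then on, (3) and normality show that the image of $N_m$ lies in the image of $N_{m+1}$, and in that of $N_n^+$ for $n \ge m+\ell$. Hence there is an $m(k)$ such that, for all $m \ge m(k)$, the group $\Gamma_m$ has image $G(k)$, while $N_m$ and $N_m^+$ both have image a fixed normal subgroup $N(k)$. \medskip

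We call the orbits of $N(k)$ on $T_k$ {\it blocks}. They have a common size $\nu_k$, with $\nu_0=1$. The integer $\delta_k=\nu_k/\nu_{k-1} \le d$ is the size of the orbit of the last edge of a path under the stabilizer in $N(k)$ of its first $k-1$ edges. Choose $j \ge 1$ with $\delta_j$ maximal, and put $m_0=\max(m(1),\dots,m(j))$. The essential point is that this one value $m_0$ controls the blocks for every $k$. \bigskip

\noindent {\bf Lemma 9.} {\it We have $\delta_k=\delta_j$ for $k \ge j$. For all $m \ge m_0$ and all $k$, the orbits of $N_m$ on $T_k$ are the blocks.} \medskip

\noindent {\it Proof.} Let $m \ge m_0$ and $k>j$. The group $N_m^+$ contains the subgroup of $\Gamma[-m,k-j]$ generated by the inertia groups with $w(\xi_{-m}) \notin S^+$. This subgroup is a copy of $N_{m+k-j}^+$, so it acts on the paths of length $j$ starting at $\xi_{k-j}$ as $N(j)$ acts on $T_j$. Therefore, under the stabilizer in $N_m^+$ of the segment from $\xi_0$ to $\xi_{k-1}$, the next edge has an orbit of size at least $\delta_j$. \medskip

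By induction on $k$, the orbits of $N_m^+$ on $T_k$ have size at least $\nu_j\delta_j^{k-j}$. Taking $m$ large gives $\nu_k \ge \nu_j\delta_j^{k-j}$. Since $\delta_j$ is maximal, equality holds. This proves the first assertion. It also shows that the orbits of $N_m^+$ on $T_k$ have size at least $\nu_k$, for all $m \ge m_0$ and all $k$. \medskip

Now fix $k$. The second assertion holds for large $m$, and we use descending induction. Suppose that it holds for $m+1$, where $m \ge m_0$. By (2) and the bound just proved, the orbits of $N_m^+$ are the blocks. Since $N_m^+$ is normal, $\Gamma_m$ permutes the blocks. The kernel of this action contains $N_{m+1}$, so by (3) it contains $N_m$. As $N_m \supseteq N_m^+$, the orbits of $N_m$ are the blocks. $\square$ \bigskip

\noindent {\it Proof of Theorem 3.} \smallskip

All of the above applies with the arrows reversed, and we mark the resulting objects with a prime. Choose $j$, and then $m \ge m_0$, large enough for both directions. Write $G,N,G',N'$ for $G(j),N(j),G'(j),N'(j)$. \medskip

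The group $\Gamma=\Gamma[-m,m]$ acts through $G$ on the set $T$ of paths of length $j$ starting at $\xi_m$. It also acts transitively on the set $T_k'$ of paths of length $k$ ending at $\xi_{-m}$, and the point stabilizer $\Gamma[-m-k,m]$ still maps onto $G$. Let $E_k$ be the set of blocks of $T_k'$. Apply Lemma 9 to the reversed segment $[-m,0]$, and the definition of $N$ to the segment $[0,m]$. We find that
\begin{equation}
\begin{array}{l}
\textrm{$\Gamma$ acts transitively on $E_k \times G/N$, and}\\
\textrm{the inertia groups with $w(\xi_0) \notin S$ act trivially.}
\end{array}
\end{equation}
Let $Y$ be the smooth model of $C^{(2m)}$, and let $\Sigma \subset Y$ be the finite set where the middle vertex lies in $S$. By (4), $E_k \times G/N$ defines a connected cover of $Y$ which is unramified outside $\Sigma$. The order of its monodromy group has no prime factor greater than $d$, because $\Gamma$ acts on paths through iterated wreath products of $S_d$. Note that $Y$ and $\Sigma$ do not depend on $k$. \medskip

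We denote reductions by a bar. Choose $p_0 \ge d$ so that the following hold at all places above $p>p_0$.
\begin{enumerate}[(i)]
\item $X$, $C$, $Y$ and the maps between them have good reduction, and the points of $\Sigma$ remain distinct.
\item $\bar s$ and $\bar r$ are \'etale over the complement of $\bar S$, and every vertex outside $\bar S$ has a predecessor and a successor outside $\bar S$.
\item $\bar C^{(2m)}$ is irreducible. The Galois group of a generic path of length $m$ or $2m$ induces $G$ on the paths of length $j$ which follow it. For length $m$, the inertia groups at which the initial vertex lies outside $\bar S$ generate $N$ in $G$. The reversed statements hold for $G'$ and $N'$.
\end{enumerate}
This is possible because these conditions concern the good reduction of finitely many curves, Galois covers and points. \medskip

Fix such a place, and extend to $\Omega$ the valuation defined by the special fibre of $Y$. Since $\bar s$ and $\bar r$ are generically \'etale, reduction identifies $T$ and $T_k'$ with the corresponding sets in characteristic $p$. The decomposition group in $\Gamma$ acts on them through the Galois group $\bar\Gamma$ of the reduced segment $[-m,m]$. We now use Grothendieck's specialization theorem (\cite{sga}, Exp.~XIII, \S 2): under (i), a connected cover of $Y \setminus \Sigma$ with monodromy of order prime to $p$ extends to a finite \'etale cover of the smooth model, with connected special fibre. Therefore (4) holds for $\bar\Gamma$ and $\bar S$, for every $k$. \medskip

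The rest of the proof takes place in characteristic $p$. For $n \ge m$, consider the statement
\begin{itemize}
\item[$(H_n)$] $\bar C^{(n)}$ is irreducible, and the Galois group of a generic path of length $n$ induces all of $G$ on the paths of length $j$ following it, and all of $G'$ on those preceding it.
\end{itemize}
By (iii) this holds for $m \le n \le 2m$. It has the following consequence.
\begin{itemize}
\item[$(*)$] Number the vertices of a generic path of length $n$ from $0$ to $n$. The inertia groups at which the vertices $m,\dots,n$ all lie outside $\bar S$ generate a group whose image contains $N'$. The reversed statement holds for $N$.
\end{itemize}
Indeed, this image is normal in $G'$ by $(H_n)$. By (ii) and Lemma 8(b), it contains a conjugate of each of the inertia groups which generate $N'$ in (iii). \medskip

Let $k \ge 1$, and assume $(H_n)$ for $m \le n<2m+k$. Let $J$ be the closed subgroup of $\bar\Gamma$ generated by the inertia groups with $w(\xi_0) \notin \bar S$. I claim that every orbit of $J$ on $T_k'$ has size at least $\nu_k'$. \medskip

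To see this, let $1 \le i \le k$ and $v \in T_i'$, and put $i'=\max(0,i-j)$. The last $i'$ edges of $v$, followed by the segment $[-m,m]$, form a generic path of length $2m+i'<2m+k$. On this path $\xi_0$ is vertex number $m+i'$. By $(*)$, $J$ contains a subgroup which fixes this path and induces at least $N'$ on the paths of length $j$ preceding it. Hence, under the stabilizer in $J$ of the last $i-1$ edges of $v$, the first edge has an orbit of size at least $\delta'_{i-i'}=\delta_i'$. Multiplying over $i$ proves the claim. \medskip

By (4), $J$ acts trivially on $E_k \times G/N$. Its orbits on $T_k'$ are therefore exactly the blocks, and (4) shows that $\bar\Gamma$ is transitive on $T_k' \times G/N$. Since $\bar C^{(2m+k)}$ is finite and flat over $\bar C^{(2m)}$, it follows that $\bar C^{(2m+k)}$ is irreducible. It also follows that the Galois group of a generic path of length $2m+k$ maps onto $G/N$. \medskip

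The image of this group also contains $N$. For this, delete the first edge of the path and apply the reversed form of $(*)$. The inertia groups occurring there fix the deleted edge, by Lemma 8(a). So the image is $G$, and by symmetry the image on the other side is $G'$. This proves $(H_{2m+k})$, and the theorem follows by induction. $\square$

\section{Lifting Frobenius cycles.}

Let $\sigma$ be an automorphism of $\Omega/K$. We use the following result of Chatzidakis and Hrushovski (\cite{ch}, Theorem 1.8), which is the field-theoretic form of the existence of tidy subgroups in \cite{wi}: {\it there is a finite tuple $c$ in $\Omega$, not algebraic over $\Qb$, with $\sigma^ic \in \Qb(c,\sigma^nc)$ whenever $0<i<n$.} \medskip

The degree of $\sigma^{n+1}c$ over $\Qb(c,\dots,\sigma^nc)$ is a non-increasing function of $n$. Let $a$ be its final value, attained at $n_0$, and put $L=\Qb(c,\dots,\sigma^{n_0}c)$. Then
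\begin{equation}
[L \cdot \sigma^nL:L]=a^n, \qquad n \ge 1.
\end{equation}
Put $b=[L \cdot \sigma L:\sigma L]$. If $a=b=1$, then $\sigma L=L$. \medskip

Let $L' \subset \Omega$ be a finite extension of $L$. Choose smooth projective models $X$ and $C$ of $L'$ and $L' \cdot \sigma L'$, with generic points $\xi \in X(\Omega)$ and $\eta \in C(\Omega)$. There are maps
$$s:C \rightarrow X, \qquad r:C \rightarrow X^\sigma, \qquad s(\eta)=\xi, \quad r(\eta)=\sigma\xi,$$
where $X^\sigma$ is obtained by applying $\sigma$ to the equations of $X$. Take a finite Galois extension $K'/K$ over which these curves and maps, those for $L$, and the maps between the two sets of curves are all defined. Let $e$ be the order of $\sigma$ on $K'$. The conjugates $X_i$, $C_i$ of $X$, $C$ under $\sigma^i$ depend only on $i$ modulo $e$. For $e \mid n$, a {\it cycle} of length $n$ is a family of points $c_i \in C_i$, $i \in \mathbb{Z}/n\mathbb{Z}$, with $r(c_i)=s(c_{i+1})$. \bigskip

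\noindent {\bf Proposition 10.} {\it Suppose that $(a,b) \neq (1,1)$. Then, for almost all primes of $K'$, the reduced curves have only finitely many cycles of each length over $\overline{\mathbb{F}}_p$.} \medskip

\noindent {\it Proof.} The curves for $L'$ are finite covers of those for $L$, so we may assume $L'=L$. Then $\deg s=a$ and $\deg r=b$. \medskip

Suppose first that $a \neq b$, and that there is an irreducible curve $Z$ of cycles of length $n$ at a prime of good reduction. All the maps $Z \rightarrow \bar C_i$ are nonconstant, and
$$\deg(Z \rightarrow \bar X_{i+1})=\frac{b}{a}\,\deg(Z \rightarrow \bar X_i).$$
Going once around the cycle gives $(b/a)^n=1$, which is false. \medskip

Now let $a=b \ge 2$. By (5), the curve of paths $(c_0,\dots,c_{en-1})$ with $c_i \in C_i$ is irreducible, and its generic point is determined by the first and last vertex. The normalization $D$ of this curve for $n=1$ is therefore a tidy correspondence of degree $a^e$ on $X$. For almost all primes, $\bar D$ maps onto the reduced curve of paths of length $e$, and a general vertex has at least two successors under $\bar D$. By Theorem 3 we may also assume that every $\bar D^{(n)}$ is irreducible. The paths with equal first and last vertex form a closed subset of $\bar D^{(n)}$. This subset is proper, since the last vertex of a general path can be changed. Hence it is finite. $\square$ \bigskip

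Let $W$ be the ring of Witt vectors of $\overline{\mathbb{F}}_p$, let $E$ be its field of fractions, and let $\textsf{D}$ be the open unit disc in an algebraic closure $\overline{E}$. The next lemma replaces Hensel's Lemma at a multiple fixed point. The quotient $\Psi$ in its proof appears in \cite{lu}, and congruences like the one for $\Psi(0)$ are familiar from the study of cycles modulo $p^n$ in \cite{dz}. \bigskip

\noindent {\bf Lemma 11.} {\it Let $p>3$, and let $h=h_0+h_1z+h_2z^2+\cdots \in W[[z]]$, with $p \mid h_0$. Suppose that the iterate $h^{\circ p}$ is not congruent to $z$ modulo $p$. Define $P \subset \textsf{D}$ as follows.}
\begin{enumerate}[(a)]
\item {\it If $h_1 \not\equiv 1 \pmod p$, let $P$ be the set of fixed points of $h$.}
\item {\it If $h_1 \equiv 1 \pmod p$, let $P$ consist of the points of exact period $p$ and the fixed points whose multiplier is a primitive $p$-th root of unity.}
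\end{enumerate}
{\it Then $P$ is a single nonempty orbit of $\mathrm{Gal}(\overline{E}/E)$.} \medskip

\noindent {\it Proof.} In case (a), $h(z)-z$ has Weierstrass degree $1$, so $P$ is one point. In case (b), put $\Delta(z,z')=(h(z)-h(z'))/(z-z')$ and
$$\Psi(z)=\frac{h^{\circ p}(z)-z}{h(z)-z}=\sum_{i=0}^{p-1}\ \prod_{l=0}^{i-1}\Delta\big(h^{\circ(l+1)}(z),h^{\circ l}(z)\big) \in W[[z]].$$
At a fixed point with multiplier $\mu$, the value of $\Psi$ is $1+\mu+\cdots+\mu^{p-1}$. So $P$ is the zero set of $\Psi$. \medskip

Modulo $p^2$ we have $h^{\circ l}(0) \equiv lh_0$, so the $l$-th factor at $z=0$ is congruent to $h_1+(2l+1)h_0h_2$. Since $p>3$,
$$\Psi(0) \equiv \sum_{i=0}^{p-1}\big(1+i(h_1-1)+i^2h_0h_2\big) \equiv p \pmod{p^2}.$$
By hypothesis $\Psi \not\equiv 0 \pmod p$. The Weierstrass polynomial of $\Psi$ is therefore an Eisenstein polynomial of positive degree. $\square$ \bigskip

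\noindent {\it Proof of Theorem 1.} \smallskip

By Proposition 4, it remains to produce infinitely many solutions from a branch $\sigma$ which is not of translation type. Define $L,a,b$ as above. If $a=b=1$, then $\sigma L=L$. Generators of $L$ over $\Qb$, together with a large enough finite Galois extension of $K$, then generate a field $L_0$ with $\sigma L_0=L_0$. By assumption $\sigma$ has finite order on $L_0$, and Lemma 5 applies. \medskip

Suppose now that $(a,b) \neq (1,1)$, and take $L'=L(t)$. We may assume that the function $t$ on $X$ is defined over $K'$. Since $F(t,\sigma t)=0$, we have
\begin{equation}
F(t \circ s,\ t^\sigma \circ r)=0 \quad \textrm{on} \ C.
\end{equation}
By Chebotarev's theorem, choose a prime $\mathfrak{p}$ of $K'$ whose Frobenius over $K$ is $\sigma|_{K'}$. We require that it be unramified over $\mathbb{Q}$, that the curves and maps have good reduction, that Proposition 10 hold, and that its characteristic $p$ exceed $3$, $\deg s$ and $\deg r$. Embed $\Qb$ in $\overline{E}$ by a place above $\mathfrak{p}$. \medskip

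Let $q$ be the norm of $\mathfrak{p} \cap K$, and let $Q=q^{1+el}$ with $l$ large. The automorphism $\Phi$ of $W$ which lifts the $Q$-th power map induces $\sigma$ on $K'$. Extend it to $\overline{E}$. On the special fibres it gives the Frobenius morphism $\bar X_0 \rightarrow \bar X_1$, of degree $Q$. \medskip

By the Castelnuovo--Weil inequality (\cite{ha}, Exercises V.1.9 and V.1.10), the graph of this morphism has intersection number $Q\deg s+O(\sqrt{Q})$ with $(\bar s,\bar r)_*\bar C$. When $Q>\deg r$, a point $c \in \bar C$ above the intersection contributes the ramification index of $\bar r$ at $c$, which is at most $\deg r$. Hence the number of points $c$ with
$$\bar r(c)=\Phi(\bar s(c))$$
tends to infinity with $Q$. Choose such a point at which $\bar s$ and $\bar r$ are \'etale. The points $c_i=\Phi^ic$ form a cycle of some length $n$, and $\bar s$, $\bar r$ are \'etale at each of them. \medskip

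Let $\textsf{D}_i \subset X_i(\overline{E})$ be the residue disc of $\bar s(c_i)$. On the residue disc of $c_i$, the maps $s$ and $r$ define an isomorphism $g_i:\textsf{D}_i \rightarrow \textsf{D}_{i+1}$ over $W$. In a local parameter, the return map $h=g_{n-1} \circ \cdots \circ g_0$ is a power series over $W$ with $p \mid h(0)$. If $h^{\circ p}$ were the identity modulo $p$, the reduced curves would have a one-dimensional family of cycles of length $np$. This is excluded by Proposition 10. Thus Lemma 11 gives a set $P \subset \textsf{D}_0$. \medskip

We have $\Phi g_i=g_{i+1}\Phi$. So both $\Phi$ and $g_0$ conjugate $h$ to the return map of $\textsf{D}_1$, and both carry $P$ to the corresponding set for that map. Hence $\Phi P=g_0P$. Let $z \in P$. Since $g_0P$ is a single orbit of $\mathrm{Gal}(\overline{E}/E)$, there is an element $\iota$ of this group such that $\tau=\iota\Phi$ satisfies
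$$\tau z=g_0(z).$$

The point $z$ is a vertex of a cycle of length $np$. The scheme of such cycles is projective over the local ring of $\mathfrak{p}$ and has finite special fibre. Its generic fibre is therefore finite, and $z \in X(\Qb)$. The automorphism $\tau$ induces $\sigma$ on $K'$, so it fixes $K$. If $\alpha=t(z)$ is finite, then $\tau\alpha=t^\sigma(g_0(z))$, and (6) gives $F(\alpha,\tau\alpha)=0$. \medskip

As $Q$ grows we obtain points $z$ in infinitely many residue discs, and so infinitely many $\alpha$. $\square$ \bigskip

\noindent {\it Proof of the Corollary.} \smallskip

(a) Let $\sigma$ be any branch. For finitely generated subfields $A,A'$ of $\Omega$ of transcendence degree $1$ over $K$, put $(A:A')=[AA':A']/[AA':A]$. This symbol is $\sigma$-invariant and satisfies $(A:A')(A':A'')=(A:A'')$. If $\sigma L_0=L_0$, then $(K(t):L_0)=(K(\sigma t):L_0)$. Thus $(K(t):K(\sigma t))=1$, which says that $\deg_xF=\deg_yF$. So no branch is of translation type. \medskip

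(b) By symmetry, assume that $F_x$ vanishes at $(x_0,x_0)$. With $z=t-x_0$, the equation $F(t,y)=0$ has a root $y=x_0+h(z)$, where $h$ vanishes to order $\nu \ge 2$. Embed $\Omega$ in the field of Puiseux series in $z$. Substitution of $h$, with a compatible choice of roots, defines a branch which multiplies the $z$-adic valuation by $\nu$. This branch cannot map a finitely generated field of transcendence degree $1$ onto itself, because the value group of such a field is infinite cyclic. $\square$ \bigskip

\noindent {\bf Corollary 12.} {\it There is an algorithm which, given $K$ and $F$, decides whether (1) has a solution with $\alpha \neq \alpha'$.} \medskip

\noindent {\it Proof.} We may assume that $F$ is not a multiple of $x-y$, so that only finitely many solutions have $\alpha=\alpha'$. Run two searches in parallel. The first goes through all pairs of distinct conjugates. The second looks for fields $M$ and $L_\varphi$ as in the proof of Proposition 4. Their defining properties can be tested: an automorphism of a curve is tested for infinite order by deciding whether a number is a root of unity, or whether a point on an elliptic curve is torsion. If the second search succeeds, that proof gives a computable finite list containing all solutions. By Theorem 1, one of the searches succeeds. $\square$ \bigskip

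This procedure does not decide whether the number of solutions is infinite, and I do not know an algorithm which does.

\section{Algebraic power series of finite order modulo $p$.}

For $e \ge 1$, let $h_e(z)$ be an $e$-th root of $h(z^e)$. Then $h_e^{\circ n}(z)^e=h^{\circ n}(z^e)$ for all $n$. Hence, at almost all primes, $h_e$ has finite order if and only if $h$ does. After enlarging $K$, we may therefore replace $h$ by $h_e$ whenever we wish to turn finitely many Puiseux series into Laurent series. \bigskip

\noindent {\it Proof of Theorem 2.} \smallskip

Assume (c), with $u$ a Laurent series. If $u$ has order $0$, comparison of constant terms gives $u \circ h=u$, and we subtract $u(0)$. So we may assume that $u$ has nonzero order. At almost all primes the reduction $\bar u$ has the same order, and it is fixed by an iterate of $\bar h$. Since $\overline{\mathbb{F}}_p((z))$ is a finite extension of the closed subfield generated by $\bar u$, this iterate has finite order. This proves (b), which clearly implies (a). \medskip

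Assume (a). Embed $\Omega$ in the field of Puiseux series, with $t=z$. Substitution of $h$, with a compatible choice of roots, defines an automorphism $\sigma$ of $\Omega/\Qb$. Define $L,a,b,X,C$ as in Section 5, with $L'=L$. Since $\sigma$ fixes the constants, $X_i=X$ and $C_i=C$ for all $i$. We may assume that $L \subset \Qb((z))$. The generic point $\eta$ of $C$ then has algebraic Laurent series as coordinates, and
$$r(\eta)=s(\eta \circ h).$$
By Eisenstein's theorem, $\eta$ has a nonconstant reduction $\bar\eta$ at almost all primes. If $\bar h^{\circ n}=z$, the points $\bar\eta \circ \bar h^{\circ i}$ form a nonconstant cycle of length $n$. By (a) this happens at infinitely many primes, so Proposition 10 gives $a=b=1$. \medskip

Thus $\sigma$ induces an automorphism $g$ of $X$ which fixes the centre of the $z$-adic place. If $g$ has finite order, averaging a local parameter at this point gives a nonconstant $u \in L$ with $u \circ g=\mu u$. If $g$ has infinite order, the existence of a fixed point forces $X=\mathbb{P}^1$. In a suitable coordinate $u$, the map $g$ is then $u \mapsto \mu u$ or $u \mapsto u+1$. This proves (c). $\square$ \bigskip

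\noindent {\bf Corollary 13.} {\it Let $h$ be as in Theorem 2, with $\lambda$ not a root of unity. Let $\phi=z+\cdots \in K[[z]]$ be the solution of Schr\"oder's equation $\phi \circ h=\lambda\phi$. If $\phi$ is $\mathfrak{p}$-integral for infinitely many primes $\mathfrak{p}$, then $\phi$ is algebraic.} \medskip

\noindent {\it Proof.} Modulo almost all of these primes, $h$ is conjugate to $\lambda z$, which has finite order. So there is a series $u$ as in Theorem 2(c). Replacing $h$ by $h_e$ and $\phi$ by $\phi(z^e)^{1/e}$, we may assume that $u$ is a Laurent series. Then $v=u \circ \phi^{-1}$ satisfies $v(\lambda z)=\mu v(z)$ or $v(\lambda z)=v(z)+1$. The second equation fails in the constant term. Since $\lambda$ is not a root of unity, the first forces $v$ to be a nonconstant monomial. Hence a nonzero power of $\phi$ is a constant multiple of $u$, and $\phi$ is algebraic. $\square$

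\end{document}
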